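\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cD}{{\cal D}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\Large\bf Perforated domains beyond homogenization:\\ crushed ice and the Anderson Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove $N$ randomly placed holes of size $\eps$ from a bounded domain in $\R^3$ and study the bottom of the Dirichlet spectrum. The main result concerns the meso scale $N\eps^2\asymp1$, at which the total capacity of the holes diverges. After subtraction of the homogenized potential and of a logarithmically divergent correction, the Dirichlet Laplacian converges in the norm resolvent sense to the Anderson Hamiltonian with white noise potential. For the semigroup, the remainder is bounded by a power of $\eps$. The holes have an arbitrary common shape and may overlap.

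We then show that this scale is the exact threshold. If $N\eps^2\to0$, simple eigenvalues have small Gaussian fluctuations about deterministic values. If $N\eps^2\to\infty$ and $N\eps^3\to0$, the ground state concentrates on a set of vanishing volume.
\end{abstract}

\noindent{\bf Keywords:} {\small Randomly perforated domains, meso scale approximations, crushed ice problem, Anderson Hamiltonian, Wiener sausage}

\section{Introduction}

Maz'ya and Movchan \cite{MM} approximated the solution of the Dirichlet problem, and Green's function, in a three-dimensional domain with a large non-periodic cloud of holes of size $\eps$ and spacing $d$. Their remainders are small when $\eps\ll d^{7/4}$ and $\eps\ll d^2$, respectively, and the method was later applied to the first eigenvalue \cite{MMN}. These meso scale ranges extend far past the relation $\eps\sim d^3$, under which the holes can be replaced by a bounded deterministic potential, the ``strange term'' of \cite{MK,CM}. One would like to know how far a cloud of holes continues to act as a deterministic medium, and what replaces the homogenized operator afterwards.

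We answer both questions for the bottom of the spectrum in Kac's crushed ice problem \cite{Kac}, where translates of a compact set $\eps F$ are placed independently with number density $\rho=d^{-3}$. The transition occurs at $\eps\sim d^{3/2}$. There the Dirichlet Laplacian $H$ of the perforated domain has the asymptotic representation
\begin{equation}\label{main}
H\approx\Lambda+\cH_\sigma,\qquad
\Lambda=\rho\alpha-\sigma^4\Big(\frac1{16\pi^2}\log\frac1\eps+\kappa\Big),
\end{equation}
in which
\begin{itemize}
\item $\alpha=4\pi\eps\,{\rm cap}(F)$, so that $\rho\alpha$ is the strange term, now of order $1/\eps$;
\item $\sigma=\alpha\sqrt\rho$ measures the fluctuation of the capacity per unit volume;
\item $\cH_\sigma$ is the Anderson Hamiltonian, that is, the renormalized operator $-\Delta+\sigma\xi$ with a Gaussian white noise $\xi$;
\item $\kappa$ is a constant determined by $F$ and by the normalization of $\cH_\sigma$.
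\end{itemize}
Thus the limit is random, and its potential is a distribution too rough to define an operator without renormalization.

Theorem 1 in Section \ref{smain} justifies \eqref{main} for Poisson distributed holes, in operator norm, both for the semigroup and for Green's operator. Theorem 2 in Section \ref{sthree} treats exactly $N$ holes in the whole dilute range $N\eps^3\to0$. It gives a central limit theorem for $N\eps^2\to0$, the Anderson limit for $N\eps^2\to{\rm const}>0$, and concentration of the ground state for $N\eps^2\to\infty$. Sections \ref{saux}--\ref{sreg} prepare the proofs.

For bounded total capacity $N\eps$, convergence of the eigenvalues goes back to Kac \cite{Kac} and to Rauch and Taylor \cite{RT}. Gaussian fluctuations in that regime were found by Figari, Orlandi and Teta \cite{FOT}; see also \cite{HJ}. Ozawa \cite{Oz} set the problem for $N\sim\eps^{-\beta}$, $1\le\beta<3$, and extended the Gaussian limit to exponents somewhat larger than $1$. Theorem 2 shows that it holds for all $\beta<2$ and stops at $\beta=2$. A probabilistic approach to the Gaussian fluctuations was proposed in \cite{BFK}. Eigenvalue fluctuations for crushed ice are also the subject of the recent preprint \cite{BF}, whose full text was not available to us and which may overlap with Theorem 2(i). To our knowledge, no limit has been identified before at $N\eps^2\asymp1$.

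The three-dimensional Anderson Hamiltonian was constructed in \cite{GUZ,Lab,MZ} as a limit of operators with smooth Gaussian potentials. Invariance principles such as the two-dimensional one in \cite{CGP} concern weak potentials, whereas a hole is an infinite potential. Our proof starts, like Kac's, from the Wiener sausage. It uses Varadhan's dyadic decomposition as developed by Le Gall \cite{LG2}. Lemma 1 is a quantitative form of a result of \cite{LG1}, and the logarithm in \eqref{main} is the one found in \cite{Yor,LG2} in the fluctuations of Brownian self-intersections. Moments of the planar parabolic Anderson model were expressed through intersection local times in \cite{GX}. In three dimensions the limit has no moments \cite{Lab}. We avoid this difficulty by a truncated second moment argument on a short time interval, followed by iteration.

\section{Notation and the problem in the randomly perforated region}

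Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. Let $F$ be a compact subset of the closed unit ball with ${\rm cap}(F)>0$, where the unit ball has capacity $1$. Let $\eta$ be a Poisson point process of intensity $\rho\ge1$ in $\R^3$, and let $\Omega^*$ be either $\Omega$ or $\R^3$. We denote by $H$ the Dirichlet realization of $-\Delta$ in
$$\Omega\setminus\bigcup_{O\in\eta\cap\Omega^*}(O+\eps F).$$
Its semigroup and resolvent are extended by zero to $L^2(\Omega)$. The numbers $\alpha,\sigma,\Lambda$ are as in \eqref{main}, with $\kappa$ defined in Lemma 2. Up to the end of Section \ref{smain} we assume that $\sigma\le\sigma_0$, where $\sigma_0$ is arbitrary and fixed, and that $\eps$ is sufficiently small.

Fix a smooth even function $\zeta\ge0$ with integral $1$ and support in the unit ball, and put $\zeta_\delta=\delta^{-3}\zeta(\cdot/\delta)$. Positive constants $c,C$ depend only on $\Omega,F,\zeta,\sigma_0$. We write
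$$L=\log(1/\eps),\qquad A\lesssim B\quad\mbox{for}\quad A\le CL^CB.$$
The symbol $\|\cdot\|$ denotes the $L^2$ norm of a function or the norm of an operator. The Hilbert--Schmidt norm is $\|\cdot\|_\HS$, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. A number is \emph{dyadic} if it is an integer power of $2$.

The symbols $\PP,\EE$ refer to the holes and the noise. The symbols $\bP_x,\E_x$ refer to a Brownian motion $\omega$ with generator $\Delta$ started at $x$, and $\bP_{x,y},\E_{x,y}$ to the bridge from $x$ to $y$. The transition density is $p_s(x-y)$, and
$$G_s=\int_0^sp_r\,dr,\qquad G(x)=\frac1{4\pi|x|},\qquad k_s(x)=\frac{e^{-|x|/\sqrt s}}{|x|},\qquad [h]_s=\sup_{\R^3}\,k_s*h,$$
where $0<s\le\infty$ and $h\ge0$.

\section{Auxiliary constructions}\label{saux}

\subsection{The Anderson Hamiltonian}\label{sAH}

Let $\xi$ be a standard white noise on $\R^3$. We use the following result of \cite{MZ}, proved for cubes in \cite{Lab}. For each $\sigma>0$ there are constants $C_\eps$ such that the Dirichlet operators $-\Delta+\sigma\xi*\zeta_\eps+C_\eps$ in $\Omega$ converge in probability, in the norm resolvent sense and together with each of their eigenvalues, to a self-adjoint operator $\cH_\sigma$ which is bounded below and has discrete spectrum. (A dilation reduces general $\sigma$ to $\sigma=1$.)

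This defines $\cH_\sigma$ up to an additive constant. In Section \ref{smain} we show that one may take $\cH_\sigma$ to be the limit of
\begin{equation}\label{Heps}
\cH^\eps_\sigma=-\Delta+\sigma\xi*\zeta_\eps+\frac{\sigma^2g}{\eps}+\frac{\sigma^4}{16\pi^2}\log\frac1\eps,\qquad g=\int G\,(\zeta*\zeta),
\end{equation}
and we adopt this normalization.

\subsection{Coupling of the holes with the noise}

Put $\hat\eta(a)=\rho^{-1/2}\big(\eta(a)-\rho\int a\big)$. Divide $\R^3$ into cubes $\Pi$ of side $\rho^{-1/6}$. Take $\eta(\Pi)$ to be the increasing function of $\xi(\one_\Pi)$ which has the Poisson law of mean $\rho^{1/2}$, and place the points in $\Pi$ independently and uniformly.

By the $L^1$ form of the Berry--Esseen theorem, the standardized versions of $\eta(\Pi)$ and $\xi(\one_\Pi)$ differ by $O(\rho^{-1/4})$ in $L^1$. Their fourth moments are bounded, so they differ by $O(\rho^{-1/12})$ in $L^2$. Different cubes are independent. Hence, if $\bar a$ is obtained by averaging $a$ over each cube,
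\begin{equation}\label{coup}
\|\hat\eta(a)-\xi(a)\|_2\le2\|a-\bar a\|+C\rho^{-1/12}\|a\|.
\end{equation}
The right-hand side tends to zero as $\rho\to\infty$ for each $a\in L^2$, and is at most $C\rho^{-1/12}\|a\|_{H^1}$. We use this coupling, with the same $\xi$, for all $\rho$.

For bounded $a$ with compact support define
$$\cE(a)=e^{\sqrt\rho\int a}\prod_{O\in\eta}\big(1-\rho^{-1/2}a(O)\big),\qquad
\tilde\cE(a)=e^{-\xi(a)-\|a\|^2/2}.$$
Let $I_n(a)$ be the coefficient of $z^n$ in $\cE(za)$. In particular $I_0=1$ and $I_1=-\hat\eta$. The exponential formula for Poisson processes gives
\begin{equation}\label{iso}
\EE\,\cE(a)\cE(b)=e^{\la a,b\ra},\qquad \EE\,I_n(a)I_m(b)=\delta_{nm}\la a,b\ra^n/n!.
\end{equation}
The same identities hold for $\tilde\cE$ and its coefficients $\tilde I_n$.

\subsection{Brownian motion and a single hole}

Let $W_s=\omega[0,s]-\eps F$ be the Wiener sausage. We call
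$$\varphi_s=\sqrt\rho\,\one_{W_s}\qquad\mbox{and}\qquad\psi^\delta_s=\sigma\int_0^s\zeta_\delta(\cdot-\omega_r)\,dr$$
\emph{traces} of the path, of widths $\eps$ and $\delta$ respectively, and we write $\psi=\psi^\eps$. A trace $a_s(y)$ of width $\delta$ is nondecreasing in $s$ and grows only when $|\omega_s-y|\le\delta$. Traces are subadditive under concatenation of paths and invariant under time reversal.

For a trace of width $\delta$ and $\delta^2\le s\le\infty$,
\begin{equation}\label{one}
\E_xa_s(y)\le C\sigma\,\frac{e^{-|x-y|/\sqrt s}}{|x-y|+\delta}.
\end{equation}
This follows from $G_s\le Ck_s$ and from the explicit Laplace transform of the hitting time of a ball. Order the times of the visits to the neighbourhoods of $y_1,\dots,y_n$ and use the strong Markov property. This gives
\begin{equation}\label{npt}
\E_x\prod_{i=1}^na_s(y_i)\le(C\sigma)^n\sum_\pi\prod_{i=1}^nk_s(y_{\pi(i)}-y_{\pi(i-1)}),
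\end{equation}
where $\pi$ runs over all permutations and $y_{\pi(0)}=x$. Integration yields Khas'minskii's bound
\begin{equation}\label{khas}
\E_x\la h,a_s\ra^n\le n!\,(C\sigma[h]_s)^n,\qquad h\ge0.
\end{equation}

All traces have the same far field. If $4\delta\le l\le1$ and $|x-y|\ge l/2$, then for every $r\ge0$
\begin{equation}\label{far}
|\E_xa_r(y)-\sigma G_r(x-y)|\le C\sigma\delta^{1/2}l^{-3}.
\end{equation}
For $\psi^\delta$ this follows from $|\nabla G_r(x)|\le C|x|^{-2}$. For $\varphi$, let $m$ be the equilibrium measure of $y+\eps F$, which has mass $\alpha$. The probability that this set is visited, and that the last visit occurs by time $r$, equals $G_r*m(x)$; see \cite{PS}. From any starting point, a visit after time $\eps$ has probability at most $C\alpha\eps^{-1/2}$. Therefore
$$G_r*m(x)\le\bP_x(y\in W_r)\le G_{r+\eps}*m(x)+C\eps^{1/2}\,G*m(x).$$
Since $p_r(x)\le C|x|^{-3}$, this implies \eqref{far}.

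\subsection{Path integrals}

Let $\mu=\int_\Omega\bP_x\,dx$, and let $\cO_s$ be the set of paths which stay in $\Omega$ during $[0,s]$. A functional $V$ of the path on $[0,s]$ defines an operator in $L^2(\Omega)$,
$$T_s[V]u(x)=\E_x\big[V\one_{\cO_s}u(\omega_s)\big],$$
with kernel $p_s(x-y)\E_{x,y}[V\one_{\cO_s}]$. Here $T_s[1]=e^{s\Delta}$ is the Dirichlet heat semigroup of $\Omega$, and $\|T_s[V]\|\le\sup|V|$.

Let $\nu_s$ be the restriction to $\cO_s\times\cO_s$ of the measure $\iint p_s(x-y)^2\,\bP_{x,y}\otimes\bP_{x,y}\,dx\,dy$. Its marginals are at most $s^{-3/2}\mu$. A prime will mark a functional of the second path. If $V$ also depends on $(\eta,\xi)$, then
\begin{equation}\label{HS}
\EE\|T_s[V]\|_\HS^2=\int\EE[VV']\,d\nu_s\le s^{-3/2}\int\EE\big[\E(V\one_{\cO_s}\mid\cS)^2\big]\,d\mu
\end{equation}
for every $\sigma$-field $\cS$ on path space which contains $\omega_0$ and $\omega_s$. The inequality is Jensen's. We also recall that
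\begin{equation}\label{bridge}
p_s(x-y)\,\bP_{x,y}=p_r(\omega_{s-r}-y)\,\bP_x\le r^{-3/2}\,\bP_x\quad\mbox{on the time interval }[0,s-r].
\end{equation}

Finally, for $s\le1$ and $l\le1$,
\begin{equation}\label{cone}
\mu\Big\{\omega_s\in\Omega,\ \min_{r\le s}{\rm dist}(\omega_r,\partial\Omega)\le l,\ \max_{r\le s}{\rm dist}(\omega_r,\Omega)\le l\Big\}\le Cl^c/s.
\end{equation}
Indeed, we may assume that $l$ is small and, by time reversal, that the path comes within $l$ of a point $z\in\partial\Omega$ by time $s/2$. Each dyadic shell about $z$ with radius between $Cl$ and $\sqrt l$ contains a ball of comparable radius at distance greater than $l$ from $\Omega$. So the path reaches distance $\sqrt l$ from $z$ without meeting these balls with probability at most $Cl^c$. It fails to reach that distance within time $s/2$ with probability at most $Cl/s$.

\section{The asymptotic scheme}

The operators to be compared are
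$$Z_s=e^{-s(H-\rho\alpha)}\qquad\mbox{and}\qquad\tilde Z_s=\exp\big(-s(-\Delta+\sigma\xi*\zeta_\eps+\sigma^2g/\eps)\big).$$
A path avoids the holes exactly when $\eta(W_s\cap\Omega^*)=0$. The Feynman--Kac formula therefore gives $Z_s=T_s[w_s]$ and $\tilde Z_s=T_s[\tilde w_s]$, where
\begin{equation}\label{FK}
w_s=e^{S_s+\rho|W_s\setminus\Omega^*|}\,\cE(\varphi_s\one_{\Omega^*}),\qquad\tilde w_s=e^{\tilde S_s}\,\tilde\cE(\psi_s),
\end{equation}
$$S_s=\rho\alpha s-\rho|W_s|,\qquad\tilde S_s=\tfrac12\|\psi_s\|^2-\sigma^2gs/\eps.$$
Both weights are nonnegative and multiplicative under concatenation. If a path is cut into two pieces, marked by superscripts, then
\begin{equation}\label{split}
S=S^{(1)}+S^{(2)}+J,\qquad\tilde S=\tilde S^{(1)}+\tilde S^{(2)}+\tilde J,
\end{equation}
with $J=\la\varphi^{(1)},\varphi^{(2)}\ra$ and $\tilde J=\la\psi^{(1)},\psi^{(2)}\ra$. Seen from the cut, the pieces are independent Brownian motions with a common starting point.

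Formulae \eqref{coup}, \eqref{iso} and \eqref{far} suggest that $\cE(\varphi)$ can be replaced by $\tilde\cE(\psi)$. There are two obstacles. The moments of $Z_s$ are inflated by rare, tightly coiled paths. Also, $S_s$ and $\tilde S_s$ have variances of order $s\log(1/\eps)$, and their difference need not tend to zero.

We shall work at a time $t$ which is a small power of $\eps$. The coiled paths can then be discarded with high probability. Since $Z_1=Z_t^{1/t}$, an accuracy $o(t)$ is enough, so $e^{S_t}$ and $e^{\tilde S_t}$ have to be compared only to second order. The first order difference will average out, and the second order difference will give the constant $\kappa$.

\section{Intersections of Brownian paths}

The quantities $\sigma^{-2}\la a,b\ra$, $\sigma^{-2}S$ and $\sigma^{-2}\tilde S$ do not involve $\rho$, and they behave like lengths under Brownian scaling. In the proofs of this section we therefore take $\sigma=1$ and rescale freely.

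\medskip\noindent{\bf Lemma 1.} {\em Let $\omega,\omega'$ be independent Brownian motions from the origin. Let $s_1,s_2\le s$, and let $a,b,f$ be traces of width at most $\delta\le\sqrt s$. Then, for $p\ge1$,
\begin{align}
\|\la a_{s_1},f'_{s_2}\ra\|_p&\le Cp^2\sigma^2\sqrt s,\label{mut1}\\
\|\la a_{s_1}-b_{s_1},f'_{s_2}\ra\|_2&\le C\sigma^2\sqrt s\,(\delta/\sqrt s)^{1/20}.\label{mut2}
\end{align}}

{\em Proof.} Take $s=1$. By \eqref{npt}, $\E\la a,f'\ra^n\le C^n(n!)^2\|k_1\|^{2n}$, which gives \eqref{mut1}.

For \eqref{mut2} we may assume that $\delta$ is small. Put $l=\delta^{1/10}$. The square of the left-hand side equals
$$\iint D(y,z)\,\E[f(y)f(z)]\,dy\,dz,\qquad D(y,z)=\E[(a-b)(y)\,(a-b)(z)].$$
Since $D\le\E[a(y)a(z)]+\E[b(y)b(z)]$, estimate \eqref{npt} bounds both factors from above by $C(k_1(y)+k_1(z))k_1(y-z)$. Hence the region where $\min(|y|,|z|,|y-z|)<l$ contributes at most $Cl$.

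Outside this region write
$$a_{s_1}(y)b_{s_1}(z)=\int_0^{s_1}(b_{s_1}-b_r)(z)\,da_r(y)+\int_0^{s_1}(a_{s_1}-a_r)(y)\,db_r(z).$$
In the expectation of the first integral, the strong Markov property replaces $(b_{s_1}-b_r)(z)$ by $\E_{\omega_r}b_{s_1-r}(z)$. The only exception arises when $b=\varphi$ and $z+\eps F$ was visited before time $r$; by \eqref{one} it costs $O(\delta l^{-3})$. Apply \eqref{far}, integrate by parts in $r$, and apply \eqref{far} again. The expectation of the first integral becomes
$$\int_0^{s_1}p_{s_1-r}(y-z)\,G_r(y)\,dr+O(\delta^{1/2}l^{-4}).$$
The second integral is symmetric to the first. The main terms are the same for all pairs of traces, so $|D|\le C\delta^{1/2}l^{-4}=Cl$ there. As $\E[f(y)f(z)]$ has bounded integral, \eqref{mut2} follows. $\Box$

\medskip
Put $U_s=S_s-\tilde S_s$ and $\tau=\eps/\sqrt s$. For $\tau\le1$ let $n$ be the largest power of $2$ not exceeding $\tau^{-1/80}$. The points $\omega_{js/n}$, $0\le j\le n$, form the \emph{skeleton} of the path, and from now on $\cS$ is the $\sigma$-field they generate.

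\medskip\noindent{\bf Lemma 2.} {\em There is a constant $\kappa=\kappa(F,\zeta)$ such that, for $\tau\le1$ and $p\ge2$,
\begin{align}
\|S_s\|_p+\|\tilde S_s\|_p&\le Cp^3\sigma^2\sqrt s\,\log(2/\tau),\label{Smom}\\
\|\E(U_s\mid\cS)\|_2&\le C\sigma^2\sqrt s\,\tau^{1/200},\label{skel}\\
|\E(S_s^2-\tilde S_s^2)-2\kappa\sigma^4s|&\le C\sigma^4s\,\tau^c.\label{kappa}
\end{align}
Moreover, for $0<q\le1$,
\begin{equation}\label{dil}
\kappa(F,\zeta)-\kappa(F,\zeta_q)=\frac1{16\pi^2}\log\frac1q.
\end{equation}}

{\em Proof.} {\em Moments.} By Spitzer's theorem \cite{Sp}, $\E|W_s|/s\to\alpha$ as $s\to\infty$. Thus $\E S_s/s\to0$. By the choice of $g$, also $\E\tilde S_s/s\to0$. Let $J_s$ be the cross term in \eqref{split} for two pieces of duration $s$. Then $\E S_s=-\sum_{j\ge0}2^{-j-1}\E J_{2^js}$, and likewise for $\tilde S$. Lemma 1 gives
\begin{equation}\label{means}
|\E S_s|+|\E\tilde S_s|\le C\sqrt s,\qquad|\E U_s|\le C\sqrt s\,\tau^{1/20}.
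\end{equation}

Bisect $[0,s]$ repeatedly until the pieces have duration in $[\eps^2,2\eps^2)$. On such a piece $|\tilde S|\le C\eps$, and $\|S\|_p\le Cp^{3/2}\eps$ because the sausage lies in a ball of radius $\eps+\max_r|\omega_r-\omega_0|$. The final pieces are independent, and so are the cross terms within each generation. For $m$ independent, identically distributed centred variables one has $\|\sum X_i\|_p\le C\sqrt{pm}\,\|X_1\|_p$. By \eqref{mut1}, each of the $O(\log(2/\tau))$ generations contributes at most $Cp^{5/2}\sqrt s$ after centring. This proves \eqref{Smom}.

{\em Conditioning on the skeleton.} Take $s=1$, so that $\tau=\eps$, and bisect down to $n^2$ pieces. By \eqref{split}, \eqref{mut2} and \eqref{means},
$$\Big\|U_1-\sum_{j=1}^{n^2}\big(U^{(j)}-\E U^{(j)}\big)\Big\|_2\le Cn^2\eps^{1/20}\le C\eps^{1/40}.$$
The functional $U^{(j)}$ is unchanged by translation and by time reversal of its piece, and reversal changes the sign of the increment of the piece. So the conditional expectation of $U^{(j)}-\E U^{(j)}$ given this increment is an even centred function. Its Hermite expansion starts at degree two.

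The increment has correlation $n^{-1/2}$ with the increment of the skeleton interval containing the piece. By Mehler's formula, further conditioning on $\cS$ reduces the $L^2$ norm by a factor of at least $n$. Each skeleton interval contains $n$ pieces, and the $n$ skeleton intervals are independent. The conditional expectation of the sum therefore has norm at most $\sqrt n\,\|U^{(1)}\|_2\le Cn^{-1/2}\log(2/\eps)$. This gives \eqref{skel}.

{\em The constant $\kappa$.} Put $\Sigma=S+\tilde S$ and $v(s)=\E\,U_s\Sigma_s$. Fix $s_1+s_2=1$ and let $\eps^2\le\min(s_1,s_2)$. By \eqref{split},
\begin{align*}
v(1)-v(s_1)-v(s_2)={}&\E\,(J-\tilde J)\Sigma+\E U^{(1)}\,\E\Sigma^{(2)}+\E U^{(2)}\,\E\Sigma^{(1)}\\
&+\E\,(U^{(1)}+U^{(2)})(J+\tilde J).
\end{align*}
The first three terms are $O(\eps^c)$ by \eqref{mut2}, \eqref{Smom} and \eqref{means}.

In the last term replace both traces by $\psi^\delta$, with $\delta=\eps^{1/1000}$. Then replace the time integrals by Riemann sums over the skeletons of the two pieces. This changes $J+\tilde J$ by $O(\delta^{1/20}+\delta^{-4}\eps^{1/160})$ in $L^2$. The result is a function of the two skeletons bounded by $C\delta^{-3}$. By \eqref{Smom} and \eqref{skel}, the last term is also $O(\eps^c)$.

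Rescale to $\eps=1$. We have shown that
$$|v(s_1+s_2)-v(s_1)-v(s_2)|\le C(s_1+s_2)^{1-c},\qquad s_1,s_2\ge1,$$
with $C$ depending on $s_1/s_2$. The case $s_1=s_2$ shows that $\hat v(s)=\lim2^{-j}v(2^js)$ exists and that $|v(s)-\hat v(s)|\le Cs^{1-c}$ for $s\ge1$. The general case shows that $\hat v$ is additive. Being measurable, it has the form $2\kappa s$. This is \eqref{kappa}.

{\em The logarithm.} Let $m(\eps)=\E\tilde S_1^2$. Replacing $\zeta$ by $\zeta_q$ in $\tilde S$ is the same as replacing $\eps$ by $q\eps$. By \eqref{kappa}, $m(q\eps)-m(\eps)$ tends to twice the left-hand side of \eqref{dil}. It therefore suffices to prove that $m(\eps)\sim L/(8\pi^2)$.

With $R=\zeta_\eps*\zeta_\eps$ we have $\frac12\|\psi_1\|^2=\iint_{r<r'<1}R(\omega_{r'}-\omega_r)\,dr\,dr'$. It\^o's formula and time reversal give
$${\rm Var}\,\tilde S_1=2\int_0^1\E|D_r|^2\,dr,\qquad D_r=\int_0^r\nabla(G_{1-r}*R)(\omega_{r'})\,dr'.$$
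Put $\Gamma=\one_{\{\eps<|y|<1\}}\nabla G$ and $D=\int_0^\infty\Gamma(\omega_r)\,dr$. We have
$$|\nabla(G_{1-r}*R)-\Gamma|\le\frac{C\eps}{(|y|+\eps)^3}+\frac C{|y|^2+1-r},\qquad G*|\Gamma|\le C\log\Big(2+\frac1{|y|}\Big).$$
For $h\ge0$, Kac's moment formula gives $\E_x(\int_0^sh(\omega_r)dr)^2\le2G_s*(h\,G_s*h)(x)$. Applied on $[0,r]$ and on $[r,\infty)$, it yields $\|D_r-D\|_2\le C|\log(r(1-r))|$.

Finally, $G*\Gamma=-y/(8\pi|y|)+O(\eps/|y|+|y|)$ for $\eps<|y|<1$. Hence
$$\E|D|^2=2\int G\,\Gamma\cdot(G*\Gamma)=\frac L{16\pi^2}+O(1).$$
Together with \eqref{means} this gives $m(\eps)=L/(8\pi^2)+O(\sqrt L)$. $\Box$

\section{Regular paths}\label{sreg}

Fix $\delta\in[\eps,1]$, and put
$$\chi=\psi^\delta,\qquad\theta_s=L^{11}\sigma^2\sqrt s.$$
For dyadic $s\in[\eps^2,1]$, a path in $\cO_s$ is called \emph{regular} if
\begin{gather}
|S_s|+|\tilde S_s|+\rho|W_s\setminus\Omega|\le\theta_s,\label{G1}\\
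[a_s]_r\le L^4\sigma\sqrt r\quad\mbox{for }a\in\{\varphi,\psi,\chi\}\mbox{ and all dyadic }r\in[\eps^2,1].\label{G2}
\end{gather}
The set of regular paths is denoted by $\cG_s$.

\medskip\noindent{\bf Lemma 3.} {\em Let $s\in[\eps^2,1]$ be dyadic, let $a,b,f\in\{\varphi,\psi,\chi\}$, and let $f$ have width at most $\sqrt s$.

{\rm(a)} $\mu(\cO_s\setminus\cG_s)\le e^{-L^3}$.

{\rm(b)} If $h\ge0$ and $[h]_s\le2L^4\sigma\sqrt s$, then
$$\E_xe^{2\la h,f_s\ra/\theta_s}\le2,\qquad p_s(x-y)\,\E_{x,y}e^{\la h,f_s\ra/\theta_s}\le Cs^{-3/2}.$$
In particular, $\int_{\cG_s\times\cG_s}e^{\la a_s,f_s'\ra/\theta_s}\,d\nu_s\le Cs^{-3/2}$.

{\rm(c)} If $\delta^{1/25}\le s/2$, then $\int_{\cG_s\times\cG_s}\la a_s-b_s,f_s'\ra^2\,d\nu_s\lesssim\sigma^4s^{-3/2}\delta^{1/25}$.}

\medskip
{\em Proof.} (a) For $S$ and $\tilde S$ use \eqref{Smom} with $p=L^3$. On $\cO_s$ we have $\rho|W_s\setminus\Omega|\le\la h,\varphi_s\ra$, where $h$ is $\sqrt\rho$ times the indicator of the $\eps$-neighbourhood of $\partial\Omega$. This neighbourhood meets any ball of radius $l$ in volume at most $C\eps l^2$. Hence $[h]_s\le C\sigma\sqrt s$, and \eqref{khas} gives an exponential tail on the scale $\sigma^2\sqrt s$.

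Since $[k_r]_\infty\le C\sqrt r$, estimate \eqref{khas} also shows that, for fixed $z$, the value $k_r*a_s(z)$ exceeds $\frac12L^4\sigma\sqrt r$ with probability at most $Ce^{-cL^4}$. On $\cO_s$ the trace is supported in a fixed ball. As $k_r$ is radially decreasing, $k_r*a_s$ attains its maximum in that ball. Its Lipschitz constant is at most $C\sigma\eps^{-3}$. A union bound over $r$ and over a net of mesh $\eps^4$ completes the proof of (a).

(b) The first bound follows from \eqref{khas}. For the second, bound $f_s$ by the sum of the traces of the two halves of the bridge. Then use $2e^{u+v}\le e^{2u}+e^{2v}$, time reversal and \eqref{bridge}. The last assertion follows by taking $h=a_s(\omega)$.

(c) Take a dyadic $r\in(\frac12\delta^{1/25},\delta^{1/25}]$. The nonnegative function $f'_s-f'_{s-r}$ is at most the trace of the last piece of $\omega'$ of duration $r$. By time reversal, \eqref{bridge}, \eqref{khas} and \eqref{G2}, its contribution to the integral is $\lesssim s^{-3/2}\sigma^4r$. By \eqref{bridge} and \eqref{mut2}, the contribution of $f'_{s-r}$ is at most $Cr^{-3/2}\sigma^4\delta^{1/10}\le C\sigma^4\delta^{1/25}$. $\Box$

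\medskip
The contribution of irregular paths will be bounded in probability by the semigroup property, without taking its expectation.

\medskip\noindent{\bf Lemma 4.} {\em Let $t\in[\eps^2,1]$ be dyadic and $\theta_t\le1/4$. With probability at least $1-\eps$,
$$\|Z_t-T_t[\one_{\cG_t}w_t]\|+\|\tilde Z_t-T_t[\one_{\cG_t}\tilde w_t]\|\le\eps^{10}.$$}

{\em Proof.} We treat $Z$; the proof for $\tilde Z$ is the same. For dyadic $s\in[\eps^2,t]$ put $A_s=T_s[\one_{\cG_s}w_s]$ and $R_s=Z_s-A_s$. For $2s\le t$, let $\cD$ consist of the paths in $\cO_{2s}\setminus\cG_{2s}$ whose two halves are regular, and put $B_s=T_{2s}[\one_\cD w_{2s}]$. The kernels satisfy $0\le R_{2s}\le Z_s^2-A_s^2+B_s$ pointwise. Hence
\begin{equation}\label{rec}
\|R_{2s}\|\le\|R_s\|\,(2\|A_s\|+\|R_s\|)+\|B_s\|.
\end{equation}

By \eqref{iso}, \eqref{HS}, \eqref{FK}, \eqref{G1} and Lemma 3(b), we have $\EE\|A_s\|_\HS^2\le C\eps^{-3}$. Using also \eqref{split}, with $Q=\la\varphi_{2s},\varphi'_{2s}\ra$,
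$$\EE\|B_s\|_\HS^2\le C\int_{\cD\times\cD}e^{J+J'+Q}\,d\nu_{2s}.$$
Lemma 3(b), with $h$ the trace of the first half, gives $\int_\cD e^{4J}d\mu\le C$. On $\cD$ we have $[\varphi_{2s}]_{2s}\le2L^4\sigma\sqrt{2s}$, so the same lemma gives $\int_{\cD\times\cD}e^{4Q}d\nu_{2s}\le C\eps^{-3}$. By H\"older's inequality and Lemma 3(a),
$$\EE\|B_s\|^2_\HS\le C\eps^{-3}e^{-L^3/4}.$$

At the dyadic time $s_0\in[\eps^2,2\eps^2)$, every path satisfies $w\le e^{\rho\alpha s_0}\le C$ and $\EE\tilde w^2\le e^{2\|\psi\|^2}\le C$. Thus $\EE\|R_{s_0}\|_\HS^2\le C\eps^{-3}e^{-L^3}$.

There are at most $3L$ dyadic times. So, outside an event of probability $CL\eps^3$, all $\|A_s\|$ are at most $\eps^{-3}$, while $\|R_{s_0}\|$ and all $\|B_s\|$ are at most $e^{-L^3/10}$. Induction in \eqref{rec} gives $\|R_t\|\le e^{CL^2-L^3/10}$. $\Box$

\section{Meso scale approximation of the semigroup and of Green's operator}\label{smain}

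We can now state the main result. The holes and the noise are coupled as in Section \ref{saux}.

\medskip\noindent{\bf Theorem 1.} {\em For every $\sigma_0$ there are $c,\eps_0>0$ with the following property. If $\eps\le\eps_0$, $\rho\ge1/\eps$ and $\sigma\le\sigma_0$, then with probability at least $1-\eps^c$
\begin{equation}\label{T1}
\big\|e^{-(H-\Lambda)}-e^{-\cH_\sigma}\big\|\le\eps^c\,\big\|e^{-\cH_\sigma}\big\|,
\end{equation}
where $\Lambda$ is given by \eqref{main}. In particular, if $\eps\to0$ and $\sigma\to\sigma_*\in(0,\infty)$, then
$$\big\|(H-\Lambda-z)^{-1}-(\cH_{\sigma_*}-z)^{-1}\big\|\to0,\qquad\lambda_k(H)-\Lambda\to\lambda_k(\cH_{\sigma_*})$$
in probability, for every non-real $z$ and every $k\ge1$. Here $\lambda_k$ denotes the $k$-th eigenvalue.}

\medskip
The proof rests on a comparison at a short time.

\medskip\noindent{\bf Lemma 5.} {\em Under the assumptions of Theorem 1 there is $\gamma>0$ such that, for the dyadic $t\in(\eps^\gamma/2,\eps^\gamma]$ and with probability at least $1-\eps^c$,
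\begin{equation}\label{short}
\|\tilde Z_t-e^{t\Delta}\|\le Ct^{1/5},\qquad\|Z_t-e^{\kappa\sigma^4t}\tilde Z_t-T_t[M]\|\le t^{7/6},
\end{equation}
where $M=\frac12(S_t^2-\tilde S_t^2)-\frac12\E(S_t^2-\tilde S_t^2)$.}

\medskip
{\em Proof.} We omit the subscript $t$. Both $\delta$ and $t$ will be small powers of $\eps$ with $\delta^{1/25}\le t/2$. They are chosen after Step 3, and the exponents $c,C$ in Steps 1--3 do not depend on the choice. By the \emph{cost} of changing a functional $V$ to $V_1$ we mean $\EE\|T[\one_\cG(V-V_1)]\|_\HS^2$. Put
$$X=\sum_{j\le8}I_j,\qquad\tilde X=\sum_{j\le8}\tilde I_j.$$

{\em Step 1. Passage to the trace $\chi$.} The weight $w$ equals $e^S\cE(\varphi)$ unless the path comes within $\eps$ of $\partial\Omega$. By \eqref{iso}, \eqref{cone}, Lemma 3(b) and the Cauchy--Schwarz inequality, replacing $w$ by $e^S\cE(\varphi)$ costs at most $Ct^{-2}\eps^c$.

With $Q=\la\varphi,\varphi'\ra$, replacing $\cE(\varphi)$ by $X(\varphi)$ costs at most
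$$C\int_{\cG\times\cG}Q^9e^Q\,d\nu\le Ct^{-3/2}\theta^9\lesssim t^3.$$

Let $e_8$ be the Taylor polynomial of degree $8$ of the exponential. By \eqref{iso}, the covariance of $X(\varphi)-X(\chi)$ and $X(\varphi')-X(\chi')$ is
$$e_8(\la\varphi,\varphi'\ra)-e_8(\la\chi,\varphi'\ra)-e_8(\la\varphi,\chi'\ra)+e_8(\la\chi,\chi'\ra).$$
For $u,v\ge0$ we have $|e_8(u)-e_8(v)|\le|u-v|(e^u+e^v)$. By Lemma 3(b) and (c), replacing $X(\varphi)$ by $X(\chi)$ costs $\lesssim t^{-3/2}\delta^{1/50}$.

The last two estimates apply equally to the replacement of $\tilde w$ by $e^{\tilde S}\tilde X(\chi)$.

{\em Step 2. Passage to the Gaussian noise.} Fix a path in $\cO$. Then $\chi$ is supported in a fixed ball and $\|\chi\|_{C^1}\le C\delta^{-4}$. As a power series in $z$,
$$\cE(z\chi)=\exp\Big(-\sum_{j\ge1}\frac{z^jy_j}j\Big),\qquad y_1=\hat\eta(\chi),\quad y_j=\rho^{-j/2}\eta(\chi^j)\ \ (j\ge2).$$
So $X(\chi)$ is a fixed polynomial in $(y_1,\dots,y_8)$, and $\tilde X(\chi)$ is the same polynomial evaluated at $(\xi(\chi),\|\chi\|^2,0,\dots,0)$.

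Both vectors have $L^p(\PP)$ norms at most $C_p\delta^{-C}$. By \eqref{coup} they differ by at most $C\delta^{-C}\rho^{-1/12}$ in $L^2(\PP)$. H\"older's inequality and $\rho\ge1/\eps$ give $\|X(\chi)-\tilde X(\chi)\|_2\le C\delta^{-C}\eps^c$. Hence replacing $X(\chi)$ by $\tilde X(\chi)$ costs at most $Ct^{-3/2}\delta^{-C}\eps^c$.

{\em Step 3. The term linear in $U$.} Let $\hat\chi$ be the Riemann sum for $\chi$ over the skeleton. Put
$$Y=\one_\cG\tilde X(\chi),\qquad\hat Y=\one_{\{\text{skeleton}\,\subset\,\Omega\}}\tilde X(\hat\chi).$$
For every path, both have $L^2(\PP)$ norm at most $C\delta^{-C}$.

The skeleton has $n\ge\frac12\eps^{-1/160}$ intervals. Outside a set of $\mu$-measure $Cne^{-c\sqrt n}$, the path oscillates by at most $l=n^{-1/4}$ on each of them. For such paths $\|\tilde X(\chi)-\tilde X(\hat\chi)\|_2\le C\delta^{-C}l$. Moreover, the two indicators then agree unless the path belongs to $\cO\setminus\cG$ or to the set in \eqref{cone}. Therefore
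$$\int\big(\EE(Y-\hat Y)^2\big)^2d\mu\le C\delta^{-C}\eps^c/t.$$
Since $\hat Y$ depends on the path only through the skeleton,
$$\E(UY\mid\cS)=\E(U\mid\cS)\,\hat Y+\E\big(U(Y-\hat Y)\mid\cS\big).$$
Now \eqref{HS}, \eqref{skel} and \eqref{Smom} with $p=4$ give
$$\EE\|T[UY]\|^2_\HS\lesssim t^{-2}\delta^{-C}\eps^c.$$

Choose $\delta$ to be a power of $\eps$ so small that each product $\delta^{-C}\eps^c$ above is at most $\delta$. Then choose $\gamma$ so small that all bounds in Steps 1--3 are $\lesssim t^3$, and that the right-hand side of \eqref{kappa} at $s=t$ is at most $Ct^{3/2}$. By Lemma 4 and Chebyshev's inequality, with probability at least $1-\eps^c$,
\begin{equation}\label{red}
\|Z-T[e^SY]\|+\|\tilde Z-T[e^{\tilde S}Y]\|+\|T[UY]\|\le t^{5/4}.
\end{equation}

{\em Step 4. A bound in operator norm.} Let $V$ be a functional of the path alone, with $|V|\le1$ on $\cG$. We claim that
\begin{equation}\label{op}
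\PP\big(\|T[V(Y-\one_\cG)]\|>t^{1/5}\big)\le t.
\end{equation}
Let $K(x,y)$ be the kernel of this operator. By \eqref{iso}, Lemma 3(b) and the inequality $e^u-1\le\theta e^{u/\theta}$ for $u\ge0$,
$$\EE K(x,y)^2\le C\theta\,t^{-3/2}p_t(x-y).$$
The variable $K(x,y)$ lies in the Gaussian chaos of degree at most $8$. By hypercontractivity, $\|K(x,y)\|_{100}\le C\|K(x,y)\|_2$.

Cover $\Omega$ by $O(t^{-3/2})$ cubes of a grid of mesh $\sqrt t$, indexed by points of ${\mathbb Z}^3$, and let $K_{ij}$ be the corresponding blocks of the operator. By Minkowski's inequality, $\|K_{ij}\|_\HS$ has $L^{100}(\PP)$ norm at most $C\theta^{1/2}e^{-c|i-j|^2}$. The operator norm is at most $\sum_j\max_i\|K_{i,i+j}\|_\HS$. Its $L^{100}(\PP)$ norm is therefore $\lesssim t^{1/4-3/200}$, and \eqref{op} follows.

{\em Step 5. Conclusion.} By \eqref{HS}, \eqref{Smom} and Lemma 3(a), the operators $T[1-\one_\cG]$ and $T[(1-\one_\cG)M]$ have norms at most $\eps$. The first bound in \eqref{short} now follows from \eqref{red}, \eqref{op} and the inequality $|e^{\tilde S}-1|\le2\theta$ on $\cG$.

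For the second, put $V=e^S-e^{\tilde S+\kappa\sigma^4t}-U$. On $\cG$, Taylor's formula and \eqref{kappa} give $|V|\lesssim t$ and $|V-M|\lesssim t^{3/2}$. By \eqref{red}, up to an error $O(t^{5/4})$ the operator $Z-e^{\kappa\sigma^4t}\tilde Z$ equals
$$T[VY]=T[M]+T[V(Y-\one_\cG)]+T[\one_\cG(V-M)]-T[(1-\one_\cG)M].$$
Using \eqref{op}, the last three terms have norms $\lesssim t^{6/5}$. $\Box$

\medskip
{\em Proof of Theorem 1.} The natural bound $\|T_t[M]\|\lesssim t$ does not survive $1/t$ iterations, so we use the cancellation in $M$. Since $\E_xM=0$ for every $x$,
$$T_t[M]u(x)=\E_x\big[M\,(\one_{\cO_t}u(\omega_t)-u(x))\big].$$
By \eqref{Smom}, $\|M\|_2\lesssim t$. Also
$$\int(\one_{\cO_t}u(\omega_t)-u(\omega_0))^2\,d\mu\le2\la u,(1-e^{t\Delta})u\ra.$$
Put $A=Z_t$, $B=e^{\kappa\sigma^4t}\tilde Z_t$ and $\beta=\|B\|$. On the event of Lemma 5 we obtain
$$\|(A-B)u\|\lesssim t^{7/6}\|u\|+t\,\la u,(1-e^{t\Delta})u\ra^{1/2}.$$

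By \eqref{short}, $|\beta-1|\le Ct^{1/5}$, and $1-e^{t\Delta}\le\beta-B+Ct^{1/5}$ as quadratic forms. Since $0\le B\le\beta$, the spectral theorem gives $\|B^k(\beta-B)B^k\|\le\beta^{2k+1}/(2k+1)$. With $m=1/t$ it follows that
$$\vartheta:=\sum_{k=0}^{m-1}\beta^{-k-1}\|(A-B)B^k\|\lesssim t^{1/6}+t\sqrt m+t^{1/10}\lesssim t^{1/10}.$$
The identity $A^j-B^j=\sum_{k<j}A^{j-1-k}(A-B)B^k$ shows by induction that $\|A^j\|\le2\beta^j$ for $j\le m$. It then gives $\|A^m-B^m\|\le2\vartheta\|B^m\|$. After multiplication by $e^{\Lambda-\rho\alpha}$, this reads
\begin{equation}\label{comp}
\big\|e^{-(H-\Lambda)}-e^{-\cH^\eps_\sigma}\big\|\le\eps^c\,\big\|e^{-\cH^\eps_\sigma}\big\|\quad\mbox{with probability at least }1-\eps^c.
\end{equation}

It remains to remove the mollification. Fix $q\in(0,1)$ and apply \eqref{comp} with $\zeta_q$ in place of $\zeta$. By \eqref{dil}, the result is \eqref{comp} with the same $H$ and $\Lambda$, and with $\cH_\sigma^{q\eps}$ in place of $\cH^\eps_\sigma$. Hence
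\begin{equation}\label{cauchy}
\big\|e^{-\cH_\sigma^{q\eps}}-e^{-\cH_\sigma^\eps}\big\|\le C\eps^c\,\big\|e^{-\cH_\sigma^\eps}\big\|\quad\mbox{with probability at least }1-C\eps^c,
\end{equation}
with constants depending on $q$.

For fixed $\sigma$, the condition $\rho\ge1/\eps$ persists when $\eps$ is decreased. We may thus apply \eqref{cauchy} with $q=1/2$ at all scales $2^{-j}\eps$. The errors are summable. So $\exp(-\cH_\sigma^{2^{-j}\eps})$ converges almost surely in norm to a nonzero operator. With probability at least $1-C\eps^c$, this operator is within relative error $C\eps^c$ of $e^{-\cH^\eps_\sigma}$. By \eqref{cauchy} for general $q$, it does not depend on the initial $\eps$.

Consequently $\lambda_1(\cH^\eps_\sigma)=-\log\|e^{-\cH_\sigma^\eps}\|$ converges in probability as $\eps\to0$. Comparing with Section \ref{sAH}, we see that the constants in \eqref{Heps} differ from $C_\eps$ by a convergent quantity. This justifies our normalization and identifies the limit as $e^{-\cH_\sigma}$. Together with \eqref{comp} it proves \eqref{T1}.

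The convergence just proved is locally uniform in $\sigma>0$, so $\sigma\mapsto e^{-\cH_\sigma}$ is continuous in probability. Thus $e^{-(H-\Lambda)}\to e^{-\cH_{\sigma_*}}$ in norm when $\sigma\to\sigma_*$. The eigenvalues converge by the min-max principle. The resolvents converge because the function $x\mapsto(-\log x-z)^{-1}$, set equal to $0$ at $x=0$, is continuous on $[0,\infty)$. $\Box$

\section{The three regimes of the crushed ice problem}\label{sthree}

Let $O^{(1)},\dots,O^{(N)}$ be independent and uniform in $\Omega$. Let $\lambda_k^N$ be the Dirichlet eigenvalues of $\Omega\setminus\bigcup_j(O^{(j)}+\eps F)$, and let $u^N$ be a ground state, normalized in $L^2$. Define $\sigma$ and $\Lambda$ with $\rho=N/|\Omega|$, so that $\sigma^2$ is a fixed multiple of $N\eps^2$. Write $\lambda_k^0$ and $u_k$ for the Dirichlet eigenvalues and real normalized eigenfunctions of $\Omega$, and put $\bar\xi=\xi(\one_\Omega)/|\Omega|$.

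\medskip\noindent{\bf Theorem 2.} {\em Let $N\to\infty$ and $N\eps^3\to0$.

{\rm(i)} If $\sigma\to0$, then, jointly in law for any finite set of $k$ such that $\lambda_k^0$ is simple,
$$\sigma^{-1}(\lambda_k^N-\Lambda-\lambda_k^0)\to\xi(u_k^2)-\bar\xi.$$
The limit is centred Gaussian, with covariance $\int u_j^2u_k^2-|\Omega|^{-1}$.

{\rm(ii)} If $\sigma\to\sigma_*\in(0,\infty)$, then, jointly in law for any finite set of $k$,
$$\lambda_k^N-\Lambda\to\lambda_k(\cH_{\sigma_*})-\sigma_*\bar\xi.$$

{\rm(iii)} If $\sigma\to\infty$, then $\sigma^{-4}(\lambda_1^N-\rho\alpha)\to-\infty$ and $\|u^N\|_{L^1}\to0$ in probability.}

\medskip
If $N\le\eps^{-\beta}$ with $\beta<2$, then $\Lambda$ may be replaced by $\rho\alpha$ in (i). The limits in (ii) are of a different nature from those in (i): for the Anderson Hamiltonian in a cube, $-\log\PP(\lambda_k<-x)$ is of order $\sqrt x$ for large $x$ \cite{Lab}.

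We first treat small $\sigma$ for Poisson holes. In the next lemma and its proof, $O$ and $o$ are understood in probability.

\medskip\noindent{\bf Lemma 6.} {\em If $\sigma\to0$, $\rho\to\infty$ and $\lambda^0_k$ is simple, then
$$\lambda_k(H)=\Lambda+\lambda_k^0+\sigma\xi(u_k^2)+o(\sigma).$$}

{\em Proof.} Write $u=u_k$, $\lambda=\lambda_k^0$ and $D=e^{-(H-\Lambda)}-e^\Delta$. By perturbation theory for the simple eigenvalue $e^{-\lambda}$ of $e^\Delta$, it is enough to show that
\begin{equation}\label{pert}
\|D\|=o(\sigma^{1/2}),\qquad\la u,Du\ra=-\sigma e^{-\lambda}\xi(u^2)+o(\sigma).
\end{equation}
Let $c_0\le1/2$ be an admissible exponent in Theorem 1 for $\sigma_0=1$.

Suppose first that $\sigma\le\eps^{c_0/2}$. Then Lemmas 3 and 4 apply at time $1$ with $\delta=\eps$, and $\theta_1=o(\sigma)$. By \eqref{iso}, \eqref{HS}, \eqref{G1} and Lemma 3(b),
$$D=-T_1\big[\one_{\cG_1}\hat\eta(\varphi_1\one_{\Omega^*})\big]+O(\theta_1),$$
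and the first term has norm $O(\theta_1^{1/2})$. Its matrix element at $u$ is $-\hat\eta(\one_{\Omega^*}h_\varphi)$, where
$$h_a=\int_{\cG_1}u(\omega_0)u(\omega_1)\,a_1\,d\mu.$$
By Lemma 3(c),
$$\|h_\varphi-h_\psi\|^2\le\EE\big\|T_1[\one_{\cG_1}\xi(\varphi_1-\psi_1)]\big\|_\HS^2\lesssim\sigma^2\eps^{1/50}.$$
Since $u$ is bounded, Lemma 3(a) allows us to replace $\cG_1$ by $\cO_1$ in $h_\psi$ with an error $o(\sigma)$. By the Markov property the result is exactly $\sigma e^{-\lambda}\zeta_\eps*u^2$. Thus $\sigma^{-1}\one_{\Omega^*}h_\varphi\to e^{-\lambda}u^2$ in $L^2$, and \eqref{coup} gives \eqref{pert}.

If $\sigma>\eps^{c_0/2}$, introduce a second cloud, coupled to the same $\xi$, with holes of size $\eps_1=\sigma^{2/c_0}>\eps$ and with the same $\sigma$. The first case gives \eqref{pert} for that cloud. Theorem 1 applies to both clouds, so their operators $D$ differ by $O(\eps_1^{c_0})=O(\sigma^2)$. $\Box$

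\medskip
{\em Proof of Theorem 2.} We begin by showing that $\cH_\sigma-\sigma\bar\xi$ is independent of $\bar\xi$. Let $\Omega'$ be a bounded neighbourhood of $\overline\Omega$, and let $\bar\xi'$ be the mean of $\xi$ over $\Omega'$. For small $\eps$, the Gaussian field $\xi*\zeta_\eps-\bar\xi'$ on $\Omega$ is uncorrelated with $\bar\xi'$, hence independent of it. Let $\eps\to0$, and then shrink $\Omega'$ to $\overline\Omega$. Similarly, the variables $\xi(u_k^2)-\bar\xi$ are independent of $\bar\xi$.

(i), (ii). Consider Poisson holes with $\Omega^*=\Omega$, and put $\bar\eta=\hat\eta(\one_\Omega)/|\Omega|$. Let $Y$ be the vector of the chosen eigenvalues, centred and normalized as in the theorem. By Lemma 6 or Theorem 1, and by \eqref{coup},
$$(Y,\bar\eta)\to\big(Y_0+b\,\bar\xi\,(1,\dots,1),\ \bar\xi\big)$$
in probability. Here $Y_0$ is the asserted limit, which is independent of $\bar\xi$, and $b$ equals $1$ in (i) and $\sigma_*$ in (ii).

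Given $\eta(\Omega)=j$, the centres are $j$ independent uniform points. Adding a hole does not decrease any eigenvalue. So, for every vector $y$ and every $l>0$,
$$\PP(Y\le y\mid0\le\bar\eta\le l)\le\PP(Y\le y\mid\eta(\Omega)=N)\le\PP(Y\le y\mid-l\le\bar\eta\le0).$$
Let $N\to\infty$ and then $l\to0$. The middle term tends to $\PP(Y_0\le y)$ at every continuity point $y$. This proves (i) and (ii).

(iii). Since $\eps\sqrt N\to\infty$, there are Poisson processes $\eta_\pm$ of intensities $(1\pm\eps)\rho$ such that
$$\eta_-\cap\Omega\subset\{O^{(1)},\dots,O^{(N)}\}\subset\eta_+$$
with probability tending to one. Let $\sigma_\pm$ be their parameters.

Consider a cube of side $\sigma_\pm^{-2}$ perforated by $\eta_\pm$, and dilate it to the unit cube. The dilated cloud has parameter $1$, and its holes have size $\eps\sigma_\pm^2\asymp N\eps^3\to0$. Put
$$\Lambda_*=\rho\alpha-\sigma^4\Big(\frac1{16\pi^2}\log\frac1{\eps\sigma^2}+\kappa\Big).$$
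Replacing $\rho$ by $(1\pm\eps)\rho$ changes $\Lambda_*$ by $o(\sigma^4)$. By Theorem 1, the first eigenvalue $\lambda$ of the perforated cube satisfies
\begin{equation}\label{cube}
\sigma^{-4}(\lambda-\Lambda_*)\to\Theta\quad\mbox{in law},
\end{equation}
where $\Theta$ is the first eigenvalue of $\cH_1$ in the unit cube. This holds whether all holes are removed or only those centred in the cube. The law of $\Theta$ is unbounded below, since $\Theta$ has an independent Gaussian summand.

The domain $\Omega$ contains a growing number of cubes of side $\sigma_+^{-2}$ at mutual distances greater than $2\eps$. When all holes of $\eta_+$ are removed, their first eigenvalues are independent upper bounds for $\lambda_1^N$. Hence $\sigma^{-4}(\lambda_1^N-\Lambda_*)\to-\infty$ in probability. As $\Lambda_*\le\rho\alpha$ for large $N$, the first assertion follows.

Now take smooth functions $j_\Pi$, supported in cubes $\Pi$ of side $\sigma_-^{-2}$ with bounded overlap, such that $\sum j_\Pi^2=1$ and $\sum|\nabla j_\Pi|^2\le C\sigma^4$. Then
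$$\sum_\Pi\Big(\|\nabla(j_\Pi u^N)\|^2-\lambda_1^N\|j_\Pi u^N\|^2\Big)=\int\sum_\Pi|\nabla j_\Pi|^2\,(u^N)^2\le C\sigma^4,$$
and every summand on the left is nonnegative.

Fix $K>0$. Call $\Pi$ \emph{ordinary} if $\Pi\subset\Omega$ and its first eigenvalue, after removal of the holes centred in $\eta_-\cap\Pi$, is at least $\Lambda_*-K\sigma^4$. With probability tending to one, $\lambda_1^N\le\Lambda_*-2K\sigma^4$. The summand of an ordinary cube is then at least $K\sigma^4\|j_\Pi u^N\|^2$.

Let $\Omega_K$ be the part of $\Omega$ covered by the remaining cubes. We have shown that $\int_{\Omega\setminus\Omega_K}(u^N)^2\le C/K$, and so
$$\|u^N\|_{L^1}\le|\Omega_K|^{1/2}+CK^{-1/2}.$$
By \eqref{cube}, $\limsup\EE|\Omega_K|\le C\,\PP(\Theta\le-K)$. Letting $K\to\infty$ completes the proof. $\Box$

\end{document}
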